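\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\perf}{\mathrm{Perf}}
\newcommand{\perfgr}{\mathrm{Perf}^{\mathrm{gr}}}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Einf}{\mathbb{E}_\infty}
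\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{$K$-theory and rational $\mathbb{E}_\infty$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homotopy $K$-theory of an arbitrary, possibly nonconnective, rational $\Einf$-ring is that of an explicit ordinary affine scheme. The same holds for $K$-theory with finite coefficients. As a consequence, the Adams operation defined by polynomial functors has the classical weights on rational homotopy $K$-theory, and classes of rank zero in $K_0$ are nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

This paper computes the homotopy $K$-theory of every $\Einf$-ring of characteristic zero. We use the answer to extend to these rings the basic finiteness properties of the operations induced by polynomial functors.

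For a discrete commutative ring $R$, exterior powers of projective modules give $\lambda$-operations on $K_*(R)$. Two facts make them useful: classes of rank zero in $K_0(R)$ are nilpotent, and $K_*(R)_\Q$ splits into eigenspaces of the Adams operations \cite{SGA6, So85}. Barwick, Glasman, Mathew and Nikolaus \cite{BGMN} freed the construction of the operations from projective modules, by proving that every polynomial functor of stable $\infty$-categories acts on $K$-theory spaces. In particular, Schur functors act on the $K$-theory of any rational $\Einf$-ring $A$.

The two finiteness statements do not come with the construction. If $A$ is connective, trace methods compare $K(A)$ with $K(\pi_0A)$. If it is not, we know of no earlier general way to relate $K(A)$ to classical algebraic geometry, even with finite coefficients. Here we give one.

Let $k$ be a field of characteristic zero. Every $\Einf$-algebra over $k$ is represented by a cofibrant commutative dg algebra $A$, in general unbounded in both directions. Let $A^{\ev}$ be the quotient of $A$ by the ideal generated by the elements of odd degree and their differentials. Forgetting the grading of $A^{\ev}$ leaves an ordinary commutative ring, whose spectrum we call $Z_A$. Thus, if $A$ has even generators $z_i$ and odd generators $\theta_j$, then $Z_A$ is the subscheme of affine space with coordinates $z_i$ cut out by the polynomials $d\theta_j|_{\theta=0}$. Let $\KH$ denote Weibel's homotopy $K$-theory.

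\begin{theorem}\label{main}
For every cofibrant commutative dg algebra $A$ over $k$ there are natural equivalences
\[ \KH(A)\simeq \KH(Z_A), \qquad K(A)/m\simeq K(Z_A)/m \quad (m\geq 1). \]
\end{theorem}

There is no boundedness, finiteness or regularity hypothesis. The theorem can also be stated without choosing a model. It says that $\KH(A)$ is the limit of the spectra $\KH(R)$ over all $\Einf$-maps $A\to R[u^{\pm1}]$, where $R$ is an ordinary $k$-algebra and $|u|=2$ (Proposition~\ref{intrinsic}). We prove it for all truncating $\A^1$-invariant localizing invariants, under a finiteness hypothesis on $A$ if the invariant does not preserve filtered colimits.

Many theorems about varieties now carry over to nonconnective rings.

\begin{corollary}\label{finitetype}
Suppose that $A$ is built from $k$ by attaching finitely many cells.
\begin{enumerate}
\item $\KH_n(A)=0$ for $n<-\dim Z_A$.
\item Suppose that $k$ has finite $p$-cohomological dimension. Then the map $K(A)/p\to L_{K(1)}K(A)/p$ is an isomorphism on homotopy groups in all large degrees, and there is a spectral sequence
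\[ H^s_{\text{\'et}}(Z_A,\Z_p(t))\Longrightarrow \pi_{2t-s}L_{K(1)}K(A). \]
\item If $k=\mathbb{C}$, then Blanc's topological $K$-theory of $A$ is the complex $K$-theory of the space $Z_A(\mathbb{C})$, and the Chern character $K^{\mathrm{top}}(A)\otimes\mathbb{C}\to\mathrm{HP}(A)$ is an equivalence.
\end{enumerate}
\end{corollary}

\begin{remark}
If $A$ is a $p$-local $\Einf$-ring with $L_{K(1)}A=0$, then $L_{K(1)}K(A)\simeq L_{K(1)}K(A[1/p])$ by \cite{LMMT}. So Theorem~\ref{main} determines the $K(1)$-local $K$-theory of every $p$-local $\Einf$-ring of height zero.
\end{remark}

We then return to polynomial functors. The symmetric and exterior squares give an operation $S^2-\Lambda^2$ on $K_n(A)$, $n\geq0$, by \cite{BGMN}. It extends to a ring endomorphism $\psi$ of $\KH_*(A)_\Q$. Write $\KH_n(A)^{(i)}$ for the generalized eigenspace of $\psi$ with eigenvalue $2^i$.

\begin{theorem}\label{weights}
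For every rational $\Einf$-ring $A$ and every $n\in\Z$,
\[ \KH_n(A)_\Q=\bigoplus_{i\geq0}\KH_n(A)^{(i)},\qquad \KH_n(A)^{(i)}\cong\KH_n(Z_A)^{(i)}. \]
\end{theorem}

A \emph{point} of $A$ is an $\Einf$-map $x\colon A\to F[u^{\pm1}]$, with $F$ a field. It defines a \emph{rank} $\chi_x\colon K_0(A)\to K_0(F[u^{\pm1}])=\Z$.

\begin{theorem}\label{nilpotence}
Let $A$ be a rational $\Einf$-ring. A class in $K_0(A)$ is nilpotent if and only if it has rank zero at every point of $A$.
\end{theorem}

Theorem~\ref{nilpotence} concerns $K$-theory itself; polynomial functors are what allow us to remove the $\A^1$-localization. Theorem~\ref{main} is false for integral $K$-theory, already for an exterior algebra on a class of degree one. We do not determine the fiber of $K(A)\to\KH(A)$, which is a rational spectrum, and we do not know whether Theorem~\ref{weights} holds for $K_n(A)_\Q$.

The main step in the proof is to show that killing a class of odd degree is split injective on every $\A^1$-invariant theory (Theorem~\ref{odd}). We then remove the cells of $A$ one at a time. Even cells can be absorbed into a smooth base. Given two odd cells, resolution of singularities lets us assume that one boundary divides the other. A combination of the two is then an odd cycle, which we kill.

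\subsection*{Motivation and related work}

For connective $A$, Theorem~\ref{main} amounts to the fact that $\KH$ is truncating \cite{Wei89, LT19}. For algebras concentrated in even degrees it follows from Tabuada's formula for orbit categories \cite{Tab15}, which we reprove in the form we need. Burklund and Levy \cite{BL23} treat coconnective rings under regularity and flatness hypotheses. Levy and Sosnilo \cite{LS} extend trace methods to categories that admit finite resolutions by connective rings.

Clausen, Mathew, Naumann and Noel \cite[Sec.~1]{CMNN} prove descent theorems for the $K$-theory of $\Einf$-rings. They point out that Thomason's spectral sequence, and the identification of its $E_2$-term, were not available for ring spectra. Corollary~\ref{finitetype} supplies both at height zero. In a different direction, Burklund and Clausen have announced $T(n+1)$-local Galois descent for all finite groups; see \cite[Rem.~3.30]{Jin}.

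The study of a rational $\Einf$-ring through its points, and the device of killing odd classes, come from Mathew \cite{Mat17} and Burklund--Schlank--Yuan \cite{BSY}. Approximation by even rings is the idea behind the even filtration \cite{HRW}. Our proof of Theorem~\ref{odd} adapts the classical treatment of affine bundles by projective completion, and the use of resolution of singularities follows Haesemeyer \cite{Hae04}. The rationality of $\lambda$-series used for Theorem~\ref{nilpotence} is studied in \cite{MW13}.

\subsection*{Notation and conventions}

The field $k$ has characteristic zero. Degrees are homological, and \emph{cdga} means a $\Z$-graded commutative dg algebra over $k$, with the model structure of \cite{Hin97}. The word \emph{graded} refers to an additional $\Z$-grading by \emph{weight}, which introduces no signs. We write $A[x]$ for the result of freely adjoining $x$, so that $x^2=0$ if $x$ has odd degree. The letter $K$ denotes nonconnective $K$-theory. For an invariant $E$ of categories we put $E(A)=E(\perf(A))$.

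\section{Even algebras}

\subsection{Homotopy invariants}

We begin by fixing the class of invariants to which our arguments apply.

Let $\cV$ be a small, idempotent-complete, $k$-linear stable symmetric monoidal $\infty$-category in which every object is dualizable. A \emph{$\cV$-linear category} is a $\cV$-module in small idempotent-complete stable $\infty$-categories. For such a $\cD$, put $\cD[s]=\cD\otimes_k\perf(k[s])$ with $|s|=0$.

\begin{definition}
A \emph{homotopy invariant} of $\cV$-linear categories is a functor $G$ to a stable $\infty$-category which carries Karoubi sequences to cofiber sequences and inverts the functors $\cD\to\cD[s]$.
\end{definition}

\begin{remark}\label{facts}
We will use the following standard facts.
\begin{enumerate}
\item Relative tensor products over $\cV$ preserve Karoubi sequences \cite{HSS17}. So if $E$ is a homotopy invariant of $k$-linear categories and $\cC$ is $\cV$-linear, then $E(\cC\otimes_\cV-)$ is a homotopy invariant of $\cV$-linear categories.
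\item A cofiber sequence $\Phi'\to\Phi\to\Phi''$ of $\cV$-linear functors gives $G(\Phi)\simeq G(\Phi')+G(\Phi'')$. In particular, even shifts act as the identity.
\item The specializations of a $\cV$-linear functor $\cD\to\cD'[s]$ at the various $s\in k$ induce homotopic maps on $G$. For instance, let $B=\bigoplus_{i\geq0}B_i$ be an algebra with an auxiliary nonnegative grading. Then $B_0\to B\to B_0$ induce inverse equivalences, by the homotopy that multiplies $B_i$ by $s^i$.
\end{enumerate}
\end{remark}

\begin{definition}
A spectrum-valued homotopy invariant $E$ of $k$-linear categories is \emph{admissible} if it is truncating: $E(R)\to E(\pi_0R)$ is an equivalence for every connective $k$-algebra $R$.
\end{definition}

\begin{example}\label{examples}
The functor $\KH(\cC)=|K(\cC[\Delta^\bullet])|$ is admissible \cite{LT19} and preserves filtered colimits. The functor $K/m$ is a homotopy invariant of $k$-linear categories \cite{Tab17}. Hence $K/m\simeq\KH/m$, and the fiber of $K\to\KH$ is rational. Periodic cyclic homology is admissible \cite{Goo85}. For $k=\mathbb{C}$, so is topological $K$-theory \cite{Bla16, AH18, Kon21}.
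\end{example}

\subsection{The scheme of points}

Next we discuss the scheme $Z_A$ and explain in what sense it is independent of the model $A$.

\begin{definition}
A \emph{cell extension} of a cdga $B$ is a cdga $B[x_\alpha]$ on a well-ordered set of generators, or \emph{cells}, such that each $dx_\alpha$ involves only $B$ and earlier generators. A \emph{cell algebra} is a cell extension of $k$.
\end{definition}

Ordinary base change of a cell extension computes derived base change. Every cofibrant cdga is a retract of a cell algebra, and every cell algebra is the filtered union of its finite cell subalgebras.

\begin{construction}
A cdga $R$ is \emph{even} if it is concentrated in even degrees, so that its differential vanishes. We write $|R|$ for its underlying ordinary ring, and call $R$ \emph{smooth} if $|R|$ is smooth of finite type over $k$. The functor
\[ A\mapsto A^{\ev}=A/(A_{\mathrm{odd}},\,dA_{\mathrm{odd}}) \]
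is left adjoint to the inclusion of even algebras into cdgas. It therefore commutes with tensor products and filtered colimits. We put $Z_A=\Spec|A^{\ev}|$. For an ordinary $k$-algebra $R$, the set $Z_A(R)$ is the set of cdga maps $A\to R[u^{\pm1}]$.
\end{construction}

\begin{example}
The algebra $k[u^{\pm1}]$ has the model $k[u,v,\theta]$ with $d\theta=uv-1$, and $Z_A=\Gm$. For another example, take $A=k[x,y,\xi,a,b,\eta]$, where $|\xi|=-1$, $|\eta|=1$, the other generators have degree zero, and
\[ da=y\xi,\qquad db=-x\xi,\qquad d\eta=ax+by-1. \]
This is a model for $R\Gamma(\A^2\smallsetminus0,\cO)$, and $Z_A=\mathrm{SL}_2$. The reduced quotient of $\pi_*A$ is $k[x,y]$, so it does not determine $\KH(A)$.
\end{example}

\begin{proposition}\label{intrinsic}
Let $A$ be cofibrant and let $E$ be admissible. Then
\[ E(Z_A)\simeq\varprojlim_{A\to R[u^{\pm1}]}E(R). \]
The limit is over ordinary $k$-algebras $R$, of suitably bounded cardinality, equipped with an $\Einf$-map $A\to R[u^{\pm1}]$ over $k$.
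\end{proposition}

\begin{proof}
Extend $E$ to presheaves on affine $k$-schemes by taking limits. The extension turns colimits into limits and inverts naive $\A^1$-homotopy equivalences. The right side is its value on the presheaf $R\mapsto\mathrm{Map}(A,R[u^{\pm1}])$.

Let $\Omega_n$ be the cdga of polynomial forms on the $n$-simplex. By \cite{Hin97}, this presheaf is the geometric realization of
\[ Z_n(R)=\mathrm{Hom}(A,R[u^{\pm1}]\otimes\Omega_n). \]
We have $Z_0=Z_A$. Linear contraction of the simplex to a vertex gives a map $\Omega_n\to\Omega_n[s]$ with $ds=0$. It shows that $Z_0\to Z_n$ is a naive $\A^1$-homotopy equivalence, and the result follows.
\end{proof}

\subsection{Forgetting an even grading}

In this subsection we show that admissible invariants do not distinguish an even algebra $R$ from $|R|$.

\begin{construction}[Shearing]
Let $\cG=\perf(B\Gm)$ be the category of perfect graded complexes, and let $L\in\cG$ be a copy of $k$ in weight one. For $j\in\Z$, the formula
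\[ \sigma_j(V)=\bigoplus_m V_m[2jm] \]
defines a symmetric monoidal functor on graded complexes, because the shifts are even. We write $\perf(k)_j$ for $\perf(k)$ regarded as a $\cG$-linear category through $\sigma_j$. For a graded cdga $R$ we have
\[ \perfgr(R)\otimes_\cG\perf(k)_j\simeq\perf(\sigma_jR). \]
An even algebra $R$ defines a graded ring $R^{\gr}$, with $R_{2m}$ placed in weight $m$ and degree zero. Then $\sigma_1R^{\gr}=R$ and $\sigma_0R^{\gr}=|R|$.
\end{construction}

\begin{proposition}[cf.~\cite{Tab15}]\label{orbit}
Let $G$ be a homotopy invariant of $\cG$-linear categories, and let $q$ be the endomorphism of $G(\cG)$ induced by $L\otimes-$. For each $j$ there is a cofiber sequence, natural in $G$,
\[ G(\cG)\xrightarrow{1-q}G(\cG)\xrightarrow{\sigma_j}G(\perf(k)_j). \]
\end{proposition}

\begin{proof}
Let $S=k[v]$, with $v$ of weight one and degree $-2j$. On Ind-completions, the right adjoint of $\sigma_j$ sends $k$ to $S[v^{-1}]$ and identifies $\perf(k)_j$ with $\perfgr(S[v^{-1}])$. So there is a Karoubi sequence of $\cG$-linear categories
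\[ \mathcal{T}\to\perfgr(S)\to\perf(k)_j, \]
where $\mathcal{T}$ is generated by the twists of $k=S/v$.

The graded endomorphism algebra of the $S$-module $k$ is $k$ in weight zero, and it vanishes outside weights $0$ and $-1$. It is therefore a trivial square-zero extension of $k$. By Remark~\ref{facts}(3), the functors $\cG\to\mathcal{T}$ and $\cG\to\perfgr(S)$ that send the unit to $k$ and to $S$ are inverted by $G$. The cofiber sequence $L[-2j]\otimes S\to S\to k$ then identifies $G(\mathcal{T})\to G(\perfgr(S))$ with $1-q$.
\end{proof}

\begin{corollary}\label{unshear}
Let $E$ be admissible.
\begin{enumerate}
\item For graded cdgas $R$ there is a natural equivalence $E(\sigma_1R)\simeq E(\sigma_0R)$. In particular, $E(R)\simeq E(|R|)$ for even algebras $R$.
\item If $R$ is a connective graded cdga, then $E(\sigma_1R)\to E(\sigma_1\pi_0R)$ is an equivalence.
\end{enumerate}
\end{corollary}

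\begin{proof}
Apply Proposition~\ref{orbit} to the invariant that sends $\cD$ to the functor $R\mapsto E(\perfgr(R)\otimes_\cG\cD)$. Both sides of (1) are the cofiber of $1-q$. By (1), the map in (2) is equivalent to $E(\sigma_0R)\to E(\sigma_0\pi_0R)$. This is an equivalence because $E$ is truncating.
\end{proof}

\section{Killing an odd class}

The goal of this section is the following result. It involves neither commutativity of the categories nor the truncating property.

\begin{theorem}\label{odd}
Let $\theta$ have odd degree, and let $G$ be a homotopy invariant of $\perf(k[\theta])$-linear categories. Then the map $G(k[\theta])\to G(k)$ induced by the augmentation admits a retraction.
\end{theorem}

\subsection{The affine group}

We first give a geometric model for the augmentation.

Let $\Aff=\mathbb{G}_a\rtimes\Gm$ be the group of transformations $z\mapsto az+b$. We normalize weights so that the coordinate $z$ has weight one. A representation of $\Aff$ is a graded vector space with a locally nilpotent operator $\partial$ of weight $-1$; on functions, $\partial=d/dz$. Put $\cB=\perf(B\Aff)$. It is $\cG$-linear through $\Aff\to\Gm$.

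\begin{lemma}\label{affine}
Let $\Lambda$ be the free graded cdga on a class of weight one and degree $-1$. There is a $\cG$-linear symmetric monoidal equivalence $\cB\simeq\perfgr(\Lambda)$. Under it, the pullback $\cB\to\perf(\A^1/\Aff)=\cG$ is base change along the augmentation $\Lambda\to k$.
\end{lemma}

\begin{proof}
In characteristic zero, $\mathrm{QCoh}(B\Aff)$ is compactly generated by the characters of $\Aff$. So pushforward along $B\Aff\to B\Gm$ identifies it with graded modules over $R\Gamma(\mathbb{G}_a,k)$. The homology of this algebra is spanned by $1$ and the class of the extension $k\to k\oplus kz\to L$, which has weight one and degree $-1$. The algebra is therefore $\Lambda$. The pullback to $\A^1/\Aff=B\Gm$ is $\cG$-linear and symmetric monoidal, so it is base change along a map $\Lambda\to k$ of graded algebras. For weight reasons there is only one such map.
\end{proof}

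The group $\Aff$ acts on $\PP^1$ with the two orbits $\A^1$ and $\infty$. Let $\pi\colon\PP^1/\Aff\to B\Aff$ be the projection, and let $i\colon B\Aff\to\PP^1/\Aff$ be the section at infinity. The functors $\pi^*$, $\pi_*$ and $i^*$ preserve perfect complexes and are $\cB$-linear. Since $\infty$ is a Cartier divisor, there is a Karoubi sequence of $\cB$-linear categories
\begin{equation}\label{P1}
\cB_\infty\to\perf(\PP^1/\Aff)\to\perf(\A^1/\Aff),
\end{equation}
where $\cB_\infty$ is the thick subcategory generated by the sheaves $\cO_\infty\otimes L^m$, $m\in\Z$.

\subsection{A homotopy at infinity}

We will show that homotopy invariants do not see the restriction $i^*$ on $\cB_\infty$. The reason is that on the formal neighborhood of $\infty$ the equivariant line bundle $\cO(-\infty)$ has a power with any exponent $s$. The next construction makes this precise.

\begin{construction}
Let $w=1/z$ be the coordinate at infinity, so that $\partial w=-w^2$. Let $\cK$ be the free $k[s]$-module on elements $e_m$ of weight $m$, for $m\geq1$. Put $e_m=0$ for $m\leq0$, and define
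\[ w\,e_m=e_{m-1},\qquad \partial e_m=(m+s)\,e_{m-1}. \]
Both operators are locally nilpotent, and $\partial w-w\partial=-w^2$ on $\cK$. Hence $\cK$ is an $\Aff$-equivariant quasi-coherent sheaf on $\PP^1\times\Spec k[s]$, supported at infinity and flat over $k[s]$. For $N\in\cB_\infty$ we put
\[ \Phi(N)=\pi_*(N\otimes^{\mathbb{L}}\cK)[-1]\in\mathrm{QCoh}(B\Aff\times\Spec k[s]). \]
\end{construction}

\begin{lemma}\label{family}
The construction $\Phi$ is a $\cB$-linear functor $\cB_\infty\to\cB[s]$. Its specializations at $s=0$ and $s=-1$ are the $\cB$-linear functors
\[ \Phi_0(N)\simeq\pi_*N,\qquad \Phi_{-1}(N)\simeq L\otimes\pi_*(N(-\infty)). \]
\end{lemma}

\begin{proof}
Linearity is the projection formula. Multiplication by $w$ on $\cK$ is surjective, with kernel $k[s]e_1$. So $\Phi(\cO_\infty)$ is a line bundle, and therefore $\Phi$ takes perfect values.

Write $\cO(*\infty)$ for the sheaf of functions with poles at infinity. At $s=0$, the rule $e_m\mapsto z^m$ identifies $\cK$ equivariantly with $\cO(*\infty)/\cO$. At $s=-1$, the rule $e_m\mapsto z^{m-1}$ identifies $\cK$ with $L\otimes\cO(*\infty)/\cO(-\infty)$. Since $N\otimes\cO(*\infty)=0$ for $N\in\cB_\infty$, the two formulas follow.
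\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Write $|\theta|=2j-1$, so that $k[\theta]=\sigma_j\Lambda$. By Lemma~\ref{affine}, $\sigma_j$ gives a symmetric monoidal functor $\cB\to\perf(k[\theta])$ which sends $L$ to an even shift of the unit. Define a homotopy invariant of $\cB$-linear categories by
\[ G'(\cD)=G(\cD\otimes_\cB\perf(k[\theta])). \]
Tensoring with $L$ acts as the identity on $G'(\cB)$. The map in the theorem is the pullback $G'(\cB)\to G'(\perf(\A^1/\Aff))$.

There is a cofiber sequence of $\cB$-linear functors
\[ \pi_*(N(-\infty))\to\pi_*N\to i^*N. \]
By Lemma~\ref{family}, the first two functors induce homotopic maps $G'(\cB_\infty)\to G'(\cB)$. So $i^*$ induces the zero map on $G'(\cB_\infty)$. By \eqref{P1}, the map $i^*\colon G'(\perf(\PP^1/\Aff))\to G'(\cB)$ then factors through $G'(\perf(\A^1/\Aff))$. Since $i^*\pi^*$ is the identity, this factorization is the required retraction.
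\end{proof}

\section{The main result}

We now prove the general form of Theorem~\ref{main}.

\begin{theorem}\label{general}
Let $E$ be admissible and let $A$ be a finite cell extension of a smooth even algebra. Then $E(A)\to E(A^{\ev})$ is an equivalence, and hence $E(A)\simeq E(Z_A)$. If $E$ preserves filtered colimits, the same holds for every cofibrant $A$.
\end{theorem}

Throughout this section we fix $E$. For a cdga $A$ we put
\[ D(A)=\fib(E(A)\to E(A^{\ev})). \]

\subsection{Two reductions}

The first reduction removes an odd cell whose boundary is zero. The second will be used to produce such a cell.

\begin{lemma}\label{cycle}
Let $A=P[\theta,x_2,\dots,x_m]$ be a cell extension of an even algebra $P$, where $\theta$ is odd and $d\theta=0$. Then $D(A)$ is a retract of $D(A/(\theta))$.
\end{lemma}

\begin{proof}
The map $A\to A^{\ev}$ is a map of $k[\theta]$-algebras. Consider the homotopy invariant
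\[ G(\cD)=\fib\big(E(\perf(A)\otimes_{k[\theta]}\cD)\to E(\perf(A^{\ev})\otimes_{k[\theta]}\cD)\big). \]
We have $G(k[\theta])=D(A)$. By Theorem~\ref{odd}, it suffices to identify $G(k)$ with $D(A/(\theta))$.

Resolve $k$ by $k[\theta,z]$ with $dz=\theta$. Then $G(k)$ is the fiber of $E(A[z])\to E(A^{\ev}[z])$, where $z$ is a cycle in the target. Setting $z=\theta=0$ gives a commutative square
\[ \begin{array}{ccc} A[z]&\longrightarrow&A^{\ev}[z]\\ \downarrow&&\downarrow\\ A/(\theta)&\longrightarrow&A^{\ev}. \end{array} \]
The left map is a quasi-isomorphism, because $A$ is a cell extension of $P\otimes k[\theta]$. The right map is inverted by $E$, by Remark~\ref{facts}(3). Finally, $A^{\ev}=(A/(\theta))^{\ev}$.
\end{proof}

\begin{lemma}\label{blowup}
Let $P$ be a smooth even algebra which is a domain, and let $A$ be a cell extension of $P$. Let $f,g\in P$ be homogeneous, with $f\neq0$. Suppose that $D(P'\otimes_PA)=0$ for every map $P\to P'$ of smooth even algebras such that one of $f,g$ divides the other in $P'$. Then $D(A)=0$.
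\end{lemma}

\begin{proof}
The grading gives an action of $\Gm$ on $Y=\Spec|P|$. Put $\cV=\perf(Y/\Gm)=\perfgr(P^{\gr})$. Through $\sigma_1$, both $\perf(A)$ and $\perf(A^{\ev})$ are $\cV$-linear. For a smooth $\Gm$-scheme $X$ over $Y$, let $G(X)$ be the fiber of
\[ E\big(\perf(X/\Gm)\otimes_\cV\perf(A)\big)\to E\big(\perf(X/\Gm)\otimes_\cV\perf(A^{\ev})\big). \]
Since $E$ is localizing, $G$ satisfies Mayer--Vietoris for covers by invariant open subschemes; the localization sequences for these quotient stacks are in \cite{HR17}.

Suppose first that $X=\Spec|P'|$ is affine. Then $G(X)$ is the fiber of
\[ E(P'\otimes_PA)\to E(P'\otimes^{\mathbb{L}}_PA^{\ev}). \]
The algebra $P'\otimes_P^{\mathbb{L}}A^{\ev}$ is $\sigma_1$ of the connective graded algebra $P'^{\gr}\otimes^{\mathbb{L}}_{P^{\gr}}(A^{\ev})^{\gr}$. By Corollary~\ref{unshear}(2), we may replace it by the underived tensor product, which is $(P'\otimes_PA)^{\ev}$. Thus
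\begin{equation}\label{affinevalue}
G(\Spec|P'|)\simeq D(P'\otimes_PA).
\end{equation}

By Hironaka's principalization theorem, there is a composite $\rho\colon X\to Y$ of blow-ups in smooth centers such that $(f,g)\cO_X$ is invertible. The construction can be made functorial for smooth morphisms, and is then $\Gm$-equivariant \cite[Ch.~3]{Kol07}. The functor $\rho_*$ preserves perfect complexes and is $\cV$-linear, and $\rho_*\cO_X\simeq\cO_Y$. So $G(Y)=D(A)$ is a retract of $G(X)$.

The locus where $f$ generates $(f,g)\cO_X$ and the locus where $g$ generates it are invariant open subschemes that cover $X$. By Sumihiro's theorem \cite{Sum74}, each is a finite union of invariant affine opens. Every nonempty finite intersection of these affine opens is again invariant and affine, and on it one of $f,g$ divides the other. By \eqref{affinevalue} and the hypothesis, $G$ vanishes on all these intersections. Hence $G(X)=0$.
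\end{proof}

\subsection{Proof of Theorem~\ref{general}}

\begin{proof}
Let $A=P[x_1,\dots,x_m]$ be a cell extension of a smooth even algebra $P$. We show that $D(A)=0$ by induction on $m$, for all $P$ at once. If $m=0$, then $A=A^{\ev}$. Let $m\geq1$. Since $\Gm$ is connected, $P$ is a finite product of smooth even algebras that are domains. So we may assume that $P$ is a domain.

If $x_1$ is even, then $dx_1$ is an odd element of $P$ and vanishes. So $P[x_1]$ is a smooth even algebra, and $A$ has $m-1$ cells over it.

Suppose that $x_1$ is odd, and put $f=dx_1\in P$. If $f=0$, then Lemma~\ref{cycle} reduces us to $A/(x_1)$, which has $m-1$ cells over $P$. If $f\neq0$ and $m=1$, then $A\to A^{\ev}=P/f$ is a quasi-isomorphism. So we may assume that $f\neq0$ and $m\geq2$.

If $x_2$ is even, then $dx_2=ax_1$ for some $a\in P$. This is a cycle, so $af=0$ and hence $a=0$. Thus $P[x_2]$ is a smooth even algebra, and $A$ has $m-1$ cells over it.

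In the remaining case $x_2$ is odd, and $g=dx_2$ lies in the even part of $P[x_1]$, which is $P$. Let $P\to P'$ be as in Lemma~\ref{blowup}. Suppose that $g=hf$ in $P'$, where we may take $h$ homogeneous. Then $\theta=x_2-hx_1$ is an odd cycle, and
\[ P'\otimes_PA=P'[\theta,x_1,x_3,\dots,x_m] \]
is a cell presentation. If instead $f=hg$, use $\theta=x_1-hx_2$ and the cells $\theta,x_2,x_3,\dots,x_m$. In both cases Lemma~\ref{cycle} and the inductive hypothesis give $D(P'\otimes_PA)=0$. Lemma~\ref{blowup} now gives $D(A)=0$, which completes the induction.

If $E$ preserves filtered colimits, then so does $D$. It therefore vanishes on all cell algebras and on their retracts. Finally, $E(A^{\ev})\simeq E(Z_A)$ by Corollary~\ref{unshear}(1).
\end{proof}

Theorem~\ref{main} follows, by Example~\ref{examples}.

\subsection{First consequences}

\begin{proof}[Proof of Corollary~\ref{finitetype}]
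The scheme $Z_A$ is affine of finite type over $k$. Part (1) holds for $Z_A$ by \cite{Hae04}, and part (2) holds for $Z_A$ by \cite{Tho85, CM21}. They pass to $A$ because $\KH(A)\simeq\KH(Z_A)$ and because $K\to\KH$ is a $p$-adic equivalence. Part (3) holds for $Z_A$ by \cite{Bla16}. It passes to $A$ by Theorem~\ref{general}, applied to $K^{\mathrm{top}}$ and to the fiber of the Chern character.
\end{proof}

We also obtain nil-invariance with no connectivity hypothesis.

\begin{corollary}
Let $A$ be a rational $\Einf$-ring, and let $a\in\pi_nA$ be nilpotent. Let $A'$ be obtained by attaching an $\Einf$-cell along $a$. Then $\KH(A)\to\KH(A')$ is an equivalence.
\end{corollary}

\begin{proof}
Choose a cell model of $A$ and a cycle representing $a$. If $n$ is odd, then $Z_{A'}=Z_A\times\A^1$. If $n$ is even, then $A'^{\ev}=A^{\ev}/a$. A power of $a$ is the differential of an odd element, so $a$ is nilpotent in $A^{\ev}$. In both cases $\KH(Z_A)\simeq\KH(Z_{A'})$ by \cite{Wei89}.
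\end{proof}

\section{Application to polynomial operations}

In this section $k=\Q$, and we write $H(\cC)=\KH(\cC)\otimes\Q$. We prove Theorems~\ref{weights} and~\ref{nilpotence}. Both proofs need a multiplicative form of Corollary~\ref{unshear}.

\begin{lemma}\label{tensor}
Let $R$ be an even algebra and put $\cC=\perfgr(R^{\gr})$. For $j=0,1$, the map of $\Einf$-rings
\[ H(\cC)\otimes_{H(\cG),\,\sigma_j}H(\Q)\to H(\sigma_jR^{\gr}) \]
is an equivalence. Consequently there is an equivalence of $\Einf$-rings $H(R)\simeq H(|R|)$, natural in $R$.
\end{lemma}

\begin{proof}
The map $H(\cC)\otimes_{H(\cG)}H(\cD)\to H(\cC\otimes_\cG\cD)$ is a transformation of homotopy invariants in $\cD$, and it is an equivalence for $\cD=\cG$. By Proposition~\ref{orbit}, it is an equivalence for $\cD=\perf(\Q)_j$.

The ring $H(\cG)=H(\Q)[q^{\pm1}]$ is the free $\Einf$-algebra over $H(\Q)$ on the invertible class $q=[L]$. Both $\sigma_0$ and $\sigma_1$ send $q$ to $1$. They are therefore homotopic as maps of $\Einf$-rings, which gives the second assertion.
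\end{proof}

\subsection{The Adams operation}

We first extend $S^2-\Lambda^2$ to nonconnective $K$-theory. The construction is a form of Atiyah's \cite{Ati66}; see \cite{HiR26} for norms on nonconnective $K$-theory in general.

\begin{construction}\label{adams}
Let $\epsilon$ be the sign representation of $C_2$. For a small stable $\infty$-category $\cD$, with rationalization $\cD_\Q$, put
\[ \Psi(\cD)=K\big((\cD_\Q\otimes\cD_\Q)^{hC_2}\big)_\Q\,[(1-\epsilon)^{-1}]. \]
This functor is lax symmetric monoidal. On idempotent-complete $\Q$-linear categories, $C_2$-fixed points agree with $C_2$-orbits, and they preserve filtered colimits and Karoubi sequences. So $\Psi$ preserves filtered colimits.

It is also localizing. Indeed, a Karoubi sequence $\cD'\to\cD\to\cD''$ gives a $C_2$-stable filtration of $\cD\otimes\cD$ with subquotients
\[ \cD'\otimes\cD',\qquad(\cD'\otimes\cD'')\times(\cD''\otimes\cD'),\qquad\cD''\otimes\cD''. \]
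The middle term is induced. Tensoring with $\epsilon$ is equivalent to the identity on its fixed points, so it does not contribute to $\Psi$.

Since $K$ is the initial lax symmetric monoidal localizing invariant that preserves filtered colimits \cite{BGT14}, we obtain a multiplicative transformation $K\to\Psi$. For a $\Q$-linear symmetric monoidal $\cC$, the tensor product gives a further map
\[ \Psi(\cC)\to K(\mathrm{Fun}(BC_2,\cC))_\Q[(1-\epsilon)^{-1}]\simeq K(\cC)_\Q. \]
The composite is a natural $\Einf$-endomorphism $\psi$ of $K(\cC)_\Q$. Applying it to $\cC[\Delta^\bullet]$ gives a natural $\Einf$-endomorphism $\psi$ of $H(\cC)$.
\end{construction}

\begin{lemma}\label{compare}
The map $\Omega^\infty K(\cC)\to\Omega^\infty K(\cC)_\Q$ given by $\psi$ is the difference of the maps that \cite[Th.~1.1]{BGMN} attaches to $S^2$ and $\Lambda^2$.
\end{lemma}

\begin{proof}
The polynomial functor $X\mapsto X\otimes X$ from $\cD$ to $(\cD_\Q\otimes\cD_\Q)^{hC_2}$ is natural in $\cD$. By \cite{BGMN}, it induces a natural map $\Omega^\infty K\to\Omega^\infty\Psi$. The target is an additive invariant. By the universal property of $K$-theory \cite[Sec.~4.1]{BGMN} and the Yoneda lemma, such a map is determined by the image of the sphere spectrum. That image is $1$, both for this map and for the one in Construction~\ref{adams}. So the two agree. In $\mathrm{Fun}(BC_2,\cC)$ we have $X\otimes X=S^2X\oplus(\epsilon\otimes\Lambda^2X)$, and $\epsilon$ becomes $-1$ after inverting $1-\epsilon$.
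\end{proof}

\begin{proof}[Proof of Theorem~\ref{weights}]
Call a $\Q[\psi]$-module \emph{weighted} if each element is killed by a product of operators $\psi-2^i$ with $i\geq0$. Weighted modules are closed under subquotients, extensions and filtered colimits. They are the direct sums of their generalized eigenspaces, and taking a generalized eigenspace is exact on them.

We first check that $\pi_nH(Z)$ is weighted for every affine $\Q$-scheme $Z$. By passing to a colimit, it suffices to treat quasi-projective $\Q$-schemes. On smooth ones, $\KH=K$. There, Lemma~\ref{compare} and Riou's theorem \cite{Rio10}, that a natural self-map of the $K$-theory space is determined by its effect on $K_0$, show that $\psi$ is the classical second Adams operation. So the claim holds by \cite{So85}. The general case follows by induction on the dimension, using resolution of singularities and the cdh descent of $\KH$ \cite{Hae04}.

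Now choose a cell model of $A$. The equivalence $H(A)\to H(A^{\ev})$ is induced by a ring map, so it commutes with $\psi$. We may therefore replace $A$ by the even algebra $R=A^{\ev}$. Put $\cC=\perfgr(R^{\gr})$.

For $j=0,1$, let $I_j$ be the fiber of $\sigma_j\colon H(\cG)\to H(\Q)$. Its homotopy groups form the ideal of $\pi_*H(\cG)$ generated by $e=1-q$, so $I_j$ is free on $e$. The map $\psi$ acts semilinearly on $I_j$, and $\psi(e)=1-q^2=(1+q)e$. By Lemma~\ref{tensor}, we get a long exact sequence of $\Q[\psi]$-modules
\[ \pi_nH(\cC)\,e\xrightarrow{1-q}\pi_nH(\cC)\to\pi_nH(\sigma_jR^{\gr})\to\pi_{n-1}H(\cC)\,e\xrightarrow{1-q}\pi_{n-1}H(\cC), \]
in which $\psi(ae)=(1+q)\psi(a)e$. Apart from the middle term, the modules and the two outer maps do not depend on $j$. Thus $\pi_nH(R)$ and $\pi_nH(|R|)$ are extensions of the same two $\Q[\psi]$-modules. The second is weighted, hence so is the first, and their generalized eigenspaces are isomorphic as vector spaces.
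\end{proof}

\subsection{Nilpotence}

Theorem~\ref{main} controls $K_0(A)$ up to a divisible subgroup. The next lemma shows that this subgroup consists of nilpotent elements.

\begin{lemma}\label{zeta}
Let $A$ be a rational $\Einf$-ring, and let $\xi\colon K_0(A)\to F$ be a ring homomorphism to a field. There is a homomorphism $\zeta$ from $K_0(A)$ to a free abelian group such that $\ker\zeta\subset\ker\xi$.
\end{lemma}

\begin{proof}
The symmetric powers $S^m$ are polynomial functors on $\perf(A)$. By \cite[Prop.~3.7]{BGMN}, the series
\[ \zeta(M)=\sum_{m\geq0}\xi[S^mM]\,t^m\in1+tF[[t]] \]
depends only on the class of $M$ in $K_0(A)$. Every class is the class of an object, and $\zeta(M\oplus M')=\zeta(M)\zeta(M')$. So $\zeta$ is a homomorphism. The coefficient of $t$ is $\xi[M]$, which gives $\ker\zeta\subset\ker\xi$.

A perfect module $M$ is a retract of a finite cell module, say with $a$ even and $b$ odd cells. The Schur functor $S_\lambda$ kills such a cell module whenever $\lambda_{a+1}>b$, as one sees on the associated graded \cite[Sec.~1]{Del02}. It therefore kills $M$. Take $\lambda$ to be a rectangle with $a+1$ rows of length $m$. The Jacobi--Trudi formula gives
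\[ \det\big([S^{m-i+l}M]\big)_{0\leq i,l\leq a}=0\qquad\text{for all }m>b. \]
A power series over a field whose Hankel determinants of a fixed size eventually vanish is rational; see \cite{MW13}. So $\zeta$ takes values in the group of rational functions with value $1$ at $t=0$. This group is free on the irreducible polynomials with constant term $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nilpotence}]
A nilpotent class has rank zero, since each $\chi_x$ is a ring homomorphism to $\Z$. Conversely, let $y=[M]$ have rank zero at every point.

We first reduce to a finite cell algebra. Choose a cell model of $A$. The categorical dimension of $M$ is an element of $\pi_0A$, and its image under a point $x$ is $\chi_x(y)$. It therefore defines a function on $Z_A$ that vanishes at every point, hence a nilpotent function. The module $M$ and this nilpotence are both defined over some finite cell subalgebra. So we may assume that $A$ is a finite cell algebra.

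By Theorem~\ref{general} and Lemma~\ref{tensor}, there is a ring isomorphism $\pi_0H(A)\cong\pi_0H(Z_A)$. Let $y'$ be the image of $y$. A point of $Z_A$ with values in $F$ gives a map $A^{\ev}\to F[u^{\pm1}]$, and $\pi_0H(|F[u^{\pm1}]|)=\Q$. By naturality, $y'$ has rank zero at every point of $Z_A$.

For any quasi-projective $\Q$-scheme $Z$, a class of rank zero in $\pi_0H(Z)$ is nilpotent. If $Z$ is smooth, this is classical \cite[Exp.~VI]{SGA6}. In general we may assume that $Z$ is reduced. Choose a projective resolution $\widetilde{Z}\to Z$ that is an isomorphism outside a closed subscheme $W$ of smaller dimension. By cdh descent, the kernel of
\[ \pi_0H(Z)\to\pi_0H(\widetilde{Z})\times\pi_0H(W) \]
is the image of a boundary map, and so has square zero. The claim follows by induction on the dimension.

Hence $y'$ is nilpotent. So there are integers $c,N\geq1$ such that $cy^N$ lies in the kernel of $K_0(A)\to\KH_0(A)$. This kernel is divisible by Example~\ref{examples}. Let $\xi$ be any homomorphism from $K_0(A)$ to a field, and let $\zeta$ be as in Lemma~\ref{zeta}. The target of $\zeta$ is free, so $\zeta$ kills every divisible subgroup, and then also $y^N$. Thus $\xi(y)=0$. We have shown that $y$ lies in every prime ideal of $K_0(A)$, so it is nilpotent.
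\end{proof}

The following consequence verifies, in characteristic zero, the hypothesis of the descent theorem of \cite{CMNN}.

\begin{corollary}
Let $A\to B$ be a map of rational $\Einf$-rings. Suppose that $B$ is a perfect $A$-module whose rank is nonzero at every point of $A$. Then the transfer $K_0(B)_\Q\to K_0(A)_\Q$ is surjective.
\end{corollary}

\begin{proof}
The ranks of $B$ are bounded in absolute value by some $c$, since $B$ is a retract of a finite cell module. By Theorem~\ref{nilpotence}, the product of the classes $[B]-i$ over $0<|i|\leq c$ is nilpotent. So $[B]$ is a unit in $K_0(A)_\Q$. The image of the transfer is an ideal that contains $[B]$.
\end{proof}

\end{document}
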